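\documentclass[12pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}

\providecommand{\Z}{\mathbb{Z}}
\providecommand{\N}{\mathbb{N}}
\providecommand{\C}{\mathbb{C}}
\providecommand{\R}{\mathbb{R}}
\providecommand{\T}{\mathbb{T}}
\providecommand{\wh}{\widehat}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}

\numberwithin{equation}{section}

\begin{document}

\title{The endpoint of the quantitative Beurling-Helson theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous $\phi:\T\rightarrow\T$ with $\|\exp(2\pi i z\phi)\|_{A(\T)}=O(\log|z|)$ is piecewise linear. If the implied constant is less than $2/\pi$ then $\phi$ is linear, and $2/\pi$ is best possible. We also prove that these norms tend to infinity for every nonlinear $\phi$, which answers a question of Lebedev.
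\end{abstract}

\maketitle

\section{Introduction}

Let $\T:=\R/\Z$ and $e(t):=\exp(2\pi i t)$. For a continuous $f:\T^d\rightarrow\C$ put
\begin{equation*}
\wh{f}(k):=\int_{\T^d}{f(x)e(-k\cdot x)\dd x}\quad\text{and}\quad\|f\|_{A(\T^d)}:=\sum_{k\in\Z^d}{|\wh{f}(k)|}.
\end{equation*}
The functions for which this norm is finite make up the Banach algebra $A(\T^d)$.

A continuous $\phi:\T\rightarrow\T$ lifts to a continuous map $\R\rightarrow\R$. We call $x\in\T$ \emph{singular} if the lift is not affine on any neighbourhood of $x$. We say $\phi$ is \emph{piecewise linear} if it has finitely many singular points, and \emph{linear} if it has none, that is if $\phi(x)=wx+t$ with $w\in\Z$ and $t\in\T$. Our starting point is the following result.
\begin{theorem}[Beurling and Helson {\cite{BH}}]
Suppose that $\phi:\T\rightarrow\T$ is continuous and $\|e(z\phi)\|_{A(\T)}$ is bounded for $z\in\Z$. Then $\phi$ is linear.
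\end{theorem}
Kahane found that the norms have order $\log|z|$ when $\phi$ is piecewise linear but not linear \cite[Ch.\ VI, \S2]{Kah70}, and conjectured \cite{Kah63} that growth $o(\log|z|)$ forces linearity. Lebedev \cite{Leb12} was the first to allow any growth at all, namely a small power of $\log\log|z|$. Konyagin and Shkredov \cite{KS} reached $\log^{\frac{1}{22}-o(1)}|z|$, and Sanders improved the exponent:
\begin{theorem}[{\cite[Theorem 1.4]{San}}]
Suppose that $\phi:\T\rightarrow\T$ is continuous and $\|e(z\phi)\|_{A(\T)}=O_{|z|\rightarrow\infty}(\log^{\frac{1}{8}-\varepsilon}|z|)$ for some $\varepsilon>0$. Then $\phi$ is linear.
\end{theorem}
The conjecture was then proved by Ohrysko, in an averaged form:
\begin{theorem}[{\cite[Theorem 1.1 and Corollary 6.2]{Ohr}}]\label{thm.ohr}
Suppose that $\phi:\T\rightarrow\T$ is continuous and not linear. Then there is $c_\phi>0$ such that every sufficiently long interval $I\subset\Z$ has
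\begin{equation*}
\frac{1}{|I|}\sum_{z\in I}{\|e(z\phi)\|_{A(\T)}}\geq c_\phi\log|I|.
\end{equation*}
\end{theorem}
We determine what happens at the logarithmic rate itself: Kahane's examples are the only ones.
\begin{theorem}\label{thm.main}
Suppose that $\phi:\T\rightarrow\T$ is continuous and
\begin{equation*}
\|e(z\phi)\|_{A(\T)}=O_{|z|\rightarrow\infty}(\log|z|).
\end{equation*}
Then $\phi$ is piecewise linear. The same conclusion holds if there are merely intervals $I_1,I_2,\ldots\subset\Z$ with $|I_n|\rightarrow\infty$ and
\begin{equation}\label{eqn.hyp}
\frac{1}{|I_n|}\sum_{z\in I_n}{\|e(z\phi)\|_{A(\T)}}=O_{n\rightarrow\infty}(\log|I_n|).
\end{equation}
\end{theorem}
No faster rate can be allowed. Given any function $\gamma$ tending to infinity, Lebedev \cite[Corollary 3]{Leb10} constructs a $\phi$ for which every point is singular and $\|e(z\phi)\|_{A(\T)}=O(\gamma(|z|)\log|z|)$.

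Theorem \ref{thm.main} leads to the best constant in Theorem \ref{thm.ohr}, and to the extremal maps. Below $\|x\|_\T$ is the distance from $x$ to $\Z$.
\begin{theorem}\label{thm.sharp}
Suppose that $\phi:\T\rightarrow\T$ is continuous and not linear. Then, uniformly over intervals $I\subset\Z$,
\begin{equation*}
\frac{1}{|I|}\sum_{z\in I}{\|e(z\phi)\|_{A(\T)}}\geq\left(\frac{2}{\pi}-o_{|I|\rightarrow\infty}(1)\right)\log|I|.
\end{equation*}
In particular
\begin{equation}\label{eqn.limsup}
\limsup_{|z|\rightarrow\infty}{\frac{\|e(z\phi)\|_{A(\T)}}{\log|z|}}\geq\frac{2}{\pi}.
\end{equation}
Equality holds in (\ref{eqn.limsup}) if and only if
\begin{equation}\label{eqn.extremal}
\phi(x)=wx+t+r\|qx+y\|_\T\text{ for some }w\in\Z,\ t,y\in\T\text{ and }q,r\in\Z\setminus\{0\}.
\end{equation}
\end{theorem}
The results so far involve many values of $z$ at once. Lebedev \cite[Remark 5]{Leb12} asks whether the norms can stay bounded along a subsequence for a nonlinear continuous $\phi$, and shows they cannot if $\phi$ is absolutely continuous. We settle the general case by proving a form of the Beurling-Helson theorem for a single function.
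\begin{theorem}\label{thm.single}
For every $M\geq1$ there is $C(M)$ such that if $\phi:\T\rightarrow\T$ is continuous and $\|e(\phi)\|_{A(\T)}\leq M$, then $\phi(x)=wx+u(x)$ for some $w\in\Z$ and some continuous $u:\T\rightarrow[-C(M),C(M)]$. Consequently $\|e(z\phi)\|_{A(\T)}\rightarrow\infty$ as $|z|\rightarrow\infty$ for every continuous $\phi$ which is not linear.
\end{theorem}
The proof gives no bound on $C(M)$. In particular, we do not prove that a nonlinear $\phi$ has $\|e(z\phi)\|_{A(\T)}\geq c_\phi\log|z|$ for \emph{every} large $z$.

\subsection*{Notation} For a discrete Abelian group $\Lambda$ we write $B(\Lambda)$ for the algebra of Fourier-Stieltjes transforms of measures on its dual, with the total variation norm; see \cite{Rud}. By the Banach-Alaoglu theorem its closed balls are compact under pointwise convergence. The group $\T^2$ with the discrete topology is $\T^2_d$, so $A(\T^2)$ sits contractively in $B(\T^2_d)$. Finally $y_+:=\max\{y,0\}$, and $c_1:=10^{-5}$.

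\section{Proofs of Theorems \ref{thm.main} and \ref{thm.sharp}}\label{sec.proof}

Like Sanders \cite{San}, we look at the graph of $\phi$ and aim to apply a form of Cohen's idempotent theorem. However we apply it only to the singular part of the graph. Write
\begin{equation*}
\Gamma:=\{(x,\phi(x)):x\in\T\}\quad\text{and}\quad\Sigma:=\{(x,\phi(x)):x\text{ is singular}\},
\end{equation*}
which are closed subsets of $\T^2$. We thicken $\Gamma$ using the normalised Fej\'er kernel
\begin{equation*}
K_N(s):=\sum_{z\in\Z}{\omega_N(z)e(zs)}=\left(\frac{\sin\pi Ns}{N\sin\pi s}\right)^2,\quad\text{where }\omega_N(z):=\frac{1}{N}\left(1-\frac{|z|}{N}\right)_+.
\end{equation*}
For $N\in\N^*$ and $z_0\in\Z$ define
\begin{equation*}
g_{N,z_0}(x,t):=\sum_{z\in\Z}{\omega_N(z)e((z_0+z)(\phi(x)-t))},
\end{equation*}
so that $|g_{N,z_0}(x,t)|=K_N(t-\phi(x))$. To examine this near $p=(p_1,p_2)\in\T^2$ we take $\delta\in(0,1/4]$ and multiply by
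\begin{equation*}
\Delta_{p,\delta}(x,t):=\left(1-\delta^{-1}\|x-p_1\|_\T\right)_+\left(1-\delta^{-1}\|t-p_2\|_\T\right)_+.
\end{equation*}
The Fourier coefficients of $\Delta_{0,\delta}$ are non-negative and sum to $1$.

The plan is to show that the norm of $g_{N,z_0}$ is logarithmically large near each point of $\Sigma$, and bounded near every other point. Dividing by $\log N$ and taking a limit, we get an element of $B(\T^2_d)$ which is zero off $\Sigma$ and bounded below on $\Sigma$. This is close enough to being idempotent that $\Sigma$ must be finite or contain a coset of an infinite subgroup, and the second option is only open to linear maps.

There are four ingredients, which we state here and prove in \S\S\ref{sec.littlewood}--\ref{sec.pl}.

\begin{proposition*}[Proposition \ref{prop.local}]
Suppose that $e(\phi)\in A(\T)$, $p\in\Sigma$ and $\delta\in(0,1/4]$. Then $\|\Delta_{p,\delta}g_{N,z_0}\|_{A(\T^2)}\geq c_1\log N$ for all $z_0\in\Z$ and all $N\geq N_0(\phi,p,\delta)$.
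\end{proposition*}

\begin{proposition*}[Proposition \ref{prop.gap}]
Suppose that $\Sigma\subset\T^2$ is closed and infinite, $c>0$, and $f\in B(\T^2_d)$ has $f=0$ off $\Sigma$ and $|f|\geq c$ on $\Sigma$. Then $\Sigma$ contains a coset of an infinite subgroup of $\T^2$.
\end{proposition*}

\begin{lemma*}[Lemma \ref{lem.limit}]
Suppose that $\Sigma\subset\T^2$, $c,L>0$, and $g_1,g_2,\dots$ have norm at most $L$ in $A(\T^2)$. Suppose also that
\begin{enumerate}[label=(\roman*)]
\item if $p\in\Sigma$ then $\liminf_n\|\Delta_{p,\delta}g_n\|_{A(\T^2)}\geq c$ for all $\delta\in(0,1/4]$;
\item if $p\notin\Sigma$ then $\lim_n\|\Delta_{p,\delta}g_n\|_{A(\T^2)}=0$ for all sufficiently small $\delta$.
\end{enumerate}
Then there is $f\in B(\T^2_d)$ with $f=0$ off $\Sigma$ and $f\geq c^2/L$ on $\Sigma$.
\end{lemma*}

\begin{proposition*}[Proposition \ref{prop.pl}]
Suppose that $\phi$ is piecewise linear with exactly $n\geq2$ distinct slopes. Then there is a bounded function $\kappa:\Z\rightarrow[n/\pi,\infty)$ such that
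\begin{equation*}
\|e(z\phi)\|_{A(\T)}=(\kappa(z)+o_{|z|\rightarrow\infty}(1))\log|z|.
\end{equation*}
Moreover $\limsup_{|z|\rightarrow\infty}\kappa(z)=2/\pi$ if and only if $\phi$ has the form (\ref{eqn.extremal}).
\end{proposition*}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The first assertion follows from the second with $I_n=\{n+1,\dots,2n\}$, so assume (\ref{eqn.hyp}). Discarding finitely many $n$, we may suppose that $|I_n|\geq5$ and that all the norms in (\ref{eqn.hyp}) are finite. Since $e(\phi)=e((z+1)\phi)\overline{e(z\phi)}$, we have $e(\phi)\in A(\T)$.

Put $N_n:=\lfloor(|I_n|-1)/2\rfloor$ and choose $z_n$ such that $z_n+z\in I_n$ whenever $|z|\leq N_n$. By (\ref{eqn.hyp}) there is $L$ with
\begin{equation}\label{eqn.L}
\frac{1}{N_n}\sum_{|z|\leq N_n}{\|e((z_n+z)\phi)\|_{A(\T)}}\leq L\log N_n\text{ for all }n.
\end{equation}
Hence $g_n:=g_{N_n,z_n}/\log N_n$ has $\|g_n\|_{A(\T^2)}\leq L$. Hypothesis (i) of Lemma \ref{lem.limit} holds with $c=c_1$ by Proposition \ref{prop.local}. For hypothesis (ii) there are two cases.

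First suppose that $p\notin\Gamma$, and take $\delta$ so small that the support of $\Delta_{p,\delta}$ misses $\Gamma$. The function $h(x,t):=1-e(\phi(x)-t)$ is in $A(\T^2)$ and vanishes only on $\Gamma$. Let $v\geq0$ be a smooth function which is positive on $\Gamma$ and zero on the support of $\Delta_{p,\delta}$. By Wiener's lemma $h':=\overline{h}/(|h|^2+v)$ is in $A(\T^2)$, and $\Delta_{p,\delta}=\Delta_{p,\delta}h'h$. Now
\begin{equation*}
(hg_{N_n,z_n})(x,t)=\sum_{|z|\leq N_n}{(\omega_{N_n}(z)-\omega_{N_n}(z-1))e((z_n+z)(\phi(x)-t))},
\end{equation*}
and each difference is at most $N_n^{-2}$ in modulus. So by (\ref{eqn.L})
\begin{equation*}
\|\Delta_{p,\delta}g_n\|_{A(\T^2)}\leq\|h'\|_{A(\T^2)}\|hg_n\|_{A(\T^2)}\leq\|h'\|_{A(\T^2)}L/N_n\rightarrow0.
\end{equation*}

Secondly suppose that $p\in\Gamma\setminus\Sigma$, and take $\delta$ so small that the lift of $\phi$ is affine within distance $\delta$ of $p_1$. For $z\in\Z$ the function $\Delta_{p,\delta}(x,t)e(z(\phi(x)-t))$ is then a translate of the function given on $[-\frac12,\frac12]^2$ by $\Delta_{0,\delta}(x,t)e(\lambda x-zt)$, for some $\lambda\in\R$. The triangle function has non-negative Fourier transform on $\R$, so this last function has non-negative Fourier coefficients. Its norm is therefore its value at the origin, which is $1$. Since $\sum_z\omega_{N_n}(z)=1$ we get $\|\Delta_{p,\delta}g_n\|_{A(\T^2)}\leq1/\log N_n\rightarrow0$.

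Lemma \ref{lem.limit} now gives $f\in B(\T^2_d)$ with $f=0$ off $\Sigma$ and $f\geq c_1^2/L$ on $\Sigma$. Suppose that $\Sigma$ is infinite. By Proposition \ref{prop.gap} it contains a coset $q+V$ of an infinite subgroup $V$, and we may take $V$ to be closed because $\Sigma$ is. Since $q+V$ lies in a graph, projection to the first coordinate is injective on $V$. The image is thus an infinite closed subgroup of $\T$, and so is $\T$. It follows that $\Gamma=q+V$, which says that $x\mapsto\phi(q_1+x)-\phi(q_1)$ is a homomorphism. Being continuous it has the form $x\mapsto wx$, and so $\Sigma$ is empty. This contradiction shows that $\Sigma$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
If $\phi$ is not piecewise linear then by Theorem \ref{thm.main} the average over $I$, divided by $\log|I|$, tends to infinity with $|I|$, and the left side of (\ref{eqn.limsup}) is infinite.

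Otherwise $\phi$ has at least two slopes, and Proposition \ref{prop.pl} gives $\|e(z\phi)\|_{A(\T)}\geq(2/\pi-o(1))\log|z|$. This gives (\ref{eqn.limsup}). It also gives the bound on averages, since all but $o(|I|)$ of the $z\in I$ have $|z|\geq|I|/\log|I|$. The description of equality is the last part of the proposition.
\end{proof}

The value of $c_1$ plays no role above; all we used is that it is independent of $p$ and $\delta$. The implied constant in Theorem \ref{thm.main} does not control the number of singular points, as the maps (\ref{eqn.extremal}) show, but by Proposition \ref{prop.pl} it does control the number of slopes.

\section{Littlewood's conjecture}\label{sec.littlewood}

In this section $\phi:\T\rightarrow\T$ is continuous, and the notation is that of \S\ref{sec.proof}.
\begin{proposition}\label{prop.local}
Suppose that $e(\phi)\in A(\T)$, $p\in\Sigma$ and $\delta\in(0,1/4]$. Then $\|\Delta_{p,\delta}g_{N,z_0}\|_{A(\T^2)}\geq c_1\log N$ for all $z_0\in\Z$ and all $N\geq N_0(\phi,p,\delta)$.
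\end{proposition}
This is a local version of Theorem \ref{thm.ohr} with an absolute constant. The strategy of cutting off near a minimum of the phase, tilting by a linear function, and applying an inequality of Littlewood type is that of Ohrysko \cite{Ohr}. He samples on a finite subgroup, and his constant depends on the norm of a cutoff adapted to $\phi$. We work in the plane, and choose the tilt so that a cutoff of norm $1$ will do.

The first lemma is the argument of McGehee, Pigno and Smith \cite{MPS} for Littlewood's conjecture, carried out in $\R^2$.
\begin{lemma}\label{lem.mps}
Suppose that $\Phi:\R^2\rightarrow\C$ is continuous with compact support, $\ell:\R^2\rightarrow\R$ is linear and non-zero, $D\geq1$, and $\sigma_1<\dots<\sigma_J$. Put $\Phi_j:=\Phi1_{\{\ell\leq\sigma_j\}}$ and $m_j:=\|\Phi_j\|_{L_2}^2$, and suppose that
\begin{equation*}
0<\|\Phi_j\|_{L_1}\leq Dm_j\text{ for }j\leq J\quad\text{and}\quad m_{j+1}\geq25m_j\text{ for }j<J.
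\end{equation*}
Then $\|\wh{\Phi}\|_{L_1(\R^2)}\geq J/(6D)$.
\end{lemma}
\begin{proof}
Let $\mathcal{H}_\sigma$ be the space of Fourier transforms of those functions in $L_2(\R^2)$ which vanish off $\{\ell\leq\sigma\}$. We shall use the fact that
\begin{equation}\label{eqn.hardy}
\text{if }f\in\mathcal{H}_\sigma,\ h\in\mathcal{H}_0\text{ and }\Re h\geq0,\text{ then }f\exp(-h)\in\mathcal{H}_\sigma.
\end{equation}
To see this, choose coordinates in which $\ell$ is the second coordinate, and modulate $f$ so that $\sigma=0$. Then $\mathcal{H}_0$ consists of the $f\in L_2(\R^2)$ such that $f(\xi,\cdot)$ is in the Hardy space $H^2$ of the upper half-plane for almost every $\xi$. The Poisson extension of $h(\xi,\cdot)$ has non-negative real part, so $\exp(-h(\xi,\cdot))\in H^\infty$, and (\ref{eqn.hardy}) follows.

Put $f_j:=\wh{\Phi_j}/(Dm_j)\in\mathcal{H}_{\sigma_j}$. By hypothesis and Plancherel's theorem
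\begin{equation*}
|f_j|\leq1,\quad\|f_j\|_{L_2}=\frac{1}{D\sqrt{m_j}}\quad\text{and}\quad\langle\wh{\Phi},f_j\rangle=\frac{1}{D}.
\end{equation*}
Write $|f_j|=\wh{v_j}$ with $v_j\in L_2(\R^2)$, and let $h_j\in\mathcal{H}_0$ be the Fourier transform of $2v_j1_{\{\ell\leq0\}}$. As $|f_j|$ is real we have $\Re h_j=|f_j|$, and $\|h_j\|_{L_2}\leq2\|f_j\|_{L_2}$. Define
\begin{equation*}
H_j:=\sum_{k>j}{h_k}\quad\text{and}\quad T:=\sum_{j=1}^J{f_j\exp(-H_j)}.
\end{equation*}
Since $\Re H_{j-1}-\Re H_j=|f_j|\leq1$,
\begin{equation*}
|T|\leq\sum_{j=1}^J{|f_j|\exp(-\Re H_j)}\leq\sum_{j=1}^J{\int_{\Re H_j}^{\Re H_{j-1}}{\exp(1-y)\dd y}}\leq3.
\end{equation*}
By (\ref{eqn.hardy}) the function $f_j(1-\exp(-H_j))$ is in $\mathcal{H}_{\sigma_j}$, so it has the same inner product with $\wh{\Phi}$ as with $\wh{\Phi_j}$. It is pointwise at most $|H_j|$ in modulus because $\Re H_j\geq0$. Hence
\begin{equation*}
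|\langle\wh{\Phi},f_j(1-\exp(-H_j))\rangle|\leq\sqrt{m_j}\sum_{k>j}{\frac{2}{D\sqrt{m_k}}}\leq\frac{2}{D}\sum_{l\geq1}{5^{-l}}=\frac{1}{2D}.
\end{equation*}
Summing over $j$ gives $3\|\wh{\Phi}\|_{L_1}\geq|\langle\wh{\Phi},T\rangle|\geq J/(2D)$.
\end{proof}

The second lemma provides the tilt. The estimate (\ref{eqn.holder}) comes from the energy argument which Kaufman \cite{Kau} used for Marstrand's projection theorem.
\begin{lemma}\label{lem.tilt}
Suppose that $U\subset\R$ is an open interval and $\varphi:U\rightarrow\R$ is continuous and not affine. Then there are $\epsilon\in\{-1,1\}$, $a\in\R$, $E\geq1$ and an interval $X=[x_*-\rho,x_*+\rho]\subset U$ with $\rho>0$, such that $\psi(x):=\epsilon\varphi(x)-ax$ has $\psi(x)>\psi(x_*)$ for all $x\in X\setminus\{x_*\}$, and
\begin{equation}\label{eqn.holder}
|\{x\in X:\psi(x)\in Y\}|\leq E|Y|^{1/4}\text{ for every interval }Y\subset\R.
\end{equation}
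\end{lemma}
\begin{proof}
Take $[\alpha,\beta]\subset U$ on which $\varphi$ is not affine, and choose $\epsilon$ so that $\epsilon\varphi$ lies strictly below its chord over $[\alpha,\beta]$ at some point. Write $\psi_a(x):=\epsilon\varphi(x)-ax$. For all $a$ in a bounded open interval $P$ around the slope of the chord, the minimum $m(a)$ of $\psi_a$ on $[\alpha,\beta]$ is not attained at $\alpha$ or $\beta$.

The function $m$ is concave, and so is differentiable almost everywhere. If $\psi_a(x)=m(a)$ then $m(a')\leq m(a)-(a'-a)x$ for all $a'$, so $x=-m'(a)$ whenever the derivative exists. Thus $\psi_a$ has a unique minimiser for almost all $a$.

We also have $\int_P{|b-a|^{-1/2}\dd a}=O_P(1)$ uniformly in $b\in\R$, and so
\begin{equation*}
\int_P{\int_\alpha^\beta{\int_\alpha^\beta{\frac{\dd x\dd x'}{|\psi_a(x)-\psi_a(x')|^{1/2}}}}\dd a}=O_P\left(\int_\alpha^\beta{\int_\alpha^\beta{\frac{\dd x\dd x'}{|x-x'|^{1/2}}}}\right)<\infty.
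\end{equation*}
Pick $a\in P$ such that the minimiser $x_*$ is unique and the inner double integral is finite, say at most $E^2$ with $E\geq1$. Choose $\rho$ so that $X\subset[\alpha,\beta]$. Restricting the double integral to pairs with $\psi_a(x),\psi_a(x')\in Y$ gives (\ref{eqn.holder}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.local}]
In this proof we identify $\phi$ with its lift, and functions on $\T^2$ with periodic functions on $\R^2$. Since $p\in\Sigma$ there is an open interval $U$ on which $\phi$ is not affine and $\Delta_{p,\delta}(x,\phi(x))\geq3/4$. Apply Lemma \ref{lem.tilt} to $\phi|_U$. Decreasing $\rho$, we may assume that $\rho\leq1/4$ and $|\phi(x)-\phi(x_*)|\leq1/4$ for $x\in X$. Put
\begin{equation*}
\theta(x,t):=\left(1-\rho^{-1}|x-x_*|\right)_+\left(1-4|t-\phi(x_*)|\right)_+\quad\text{and}\quad\Phi:=\theta\Delta_{p,\delta}g_{N,z_0}.
\end{equation*}
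We have $\|\wh{\theta}\|_{L_1(\R^2)}=1$, so expanding $\Delta_{p,\delta}g_{N,z_0}$ in its Fourier series shows that
\begin{equation}\label{eqn.transfer}
\|\wh{\Phi}\|_{L_1(\R^2)}\leq\|\Delta_{p,\delta}g_{N,z_0}\|_{A(\T^2)}.
\end{equation}

To estimate integrals we use the measure-preserving coordinates $(x,s)$, where $s:=\epsilon(t-\phi(x))$. In these the linear functional $\ell(x,t):=\epsilon t-ax$ equals $\psi(x)+s$. The function $\Phi$ vanishes unless $x\in X$ and $|s|\leq1/2$, and $|\Phi|\leq K_N(s)$. Since $\theta\Delta_{p,\delta}$ is continuous and at least $3/4$ at $(x_*,\phi(x_*))$, there is $\rho'\in(0,\rho]$, independent of $N$ and $z_0$, such that
\begin{equation*}
|\Phi|\geq\tfrac12K_N(s)\text{ whenever }|x-x_*|\leq\rho'\text{ and }|s|\leq\rho'.
\end{equation*}
The kernel has integral $1/N$ over $[-\frac12,\frac12]$, is at most $\min\{1,(2Ns)^{-2}\}$ there, and is at least $2/5$ for $|s|\leq1/(2N)$.

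Let $\nu(\sigma):=|\{x\in X:\psi(x)\leq\sigma\}|$, which is continuous by (\ref{eqn.holder}) and vanishes at $\psi(x_*)$. Since $x_*$ is the unique minimiser, there is $\sigma_*>\psi(x_*)$ such that every $x\in X$ with $\psi(x)\leq\sigma_*$ has $|x-x_*|\leq\rho'$. Note that $\nu(\sigma_*)>0$.

Suppose that $N\geq1/\rho'$ and $\sigma\leq\sigma_*$. The points with $x\in X$, $\psi(x)\leq\sigma$ and $-1/(2N)\leq s\leq0$ have $\ell\leq\sigma$ and $|\Phi|\geq1/5$, so
\begin{equation*}
\|\Phi1_{\{\ell\leq\sigma\}}\|_{L_2}^2\geq\frac{\nu(\sigma)}{50N}.
\end{equation*}
On the other hand if $\ell\leq\sigma$ then $\psi(x)\leq\sigma+N^{-1/2}$ or $s<-N^{-1/2}$. By (\ref{eqn.holder}) this gives
\begin{equation*}
\|\Phi1_{\{\ell\leq\sigma\}}\|_{L_1}\leq\frac{\nu(\sigma+N^{-1/2})}{N}+\int_{N^{-1/2}}^\infty{\frac{\dd s}{(2Ns)^2}}\leq\frac{\nu(\sigma)+2EN^{-1/8}}{N}.
\end{equation*}
As $|\Phi|\leq1$, we conclude that if $\nu(\sigma)\geq2EN^{-1/8}$ then
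\begin{equation}\label{eqn.twosided}
\frac{\nu(\sigma)}{50N}\leq\|\Phi1_{\{\ell\leq\sigma\}}\|_{L_2}^2\leq\|\Phi1_{\{\ell\leq\sigma\}}\|_{L_1}\leq\frac{2\nu(\sigma)}{N}.
\end{equation}

Let $J$ be the largest integer with $2500^{1-J}\nu(\sigma_*)\geq2EN^{-1/8}$. Since $8\log2500<100$, we have $J\geq\frac{1}{100}\log N$ once $N$ is large in terms of $\phi$, $p$ and $\delta$. By continuity there are $\sigma_1<\dots<\sigma_J\leq\sigma_*$ with $\nu(\sigma_j)=2500^{j-J}\nu(\sigma_*)$. By (\ref{eqn.twosided}) the hypotheses of Lemma \ref{lem.mps} hold with $D=100$. Hence $\|\wh{\Phi}\|_{L_1}\geq J/600\geq c_1\log N$, and (\ref{eqn.transfer}) completes the proof.
\end{proof}

\section{Cohen's idempotent theorem}\label{sec.cohen}

Cohen's theorem \cite{Coh} describes the sets whose indicator function is a Fourier-Stieltjes transform. The function we have is only bounded away from zero on its support. Transforms with such a gap are a classical subject, in particular through the work of Host and Parreau \cite{HP} on a problem of Glicksberg, and we claim no novelty for the next result. We include a proof, adapted from It\^o and Amemiya's proof of Cohen's theorem \cite{IA}.
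\begin{proposition}\label{prop.gap}
Suppose that $\Sigma\subset\T^2$ is closed and infinite, $c>0$, and $f\in B(\T^2_d)$ has $f=0$ off $\Sigma$ and $|f|\geq c$ on $\Sigma$. Then $\Sigma$ contains a coset of an infinite subgroup of $\T^2$.
\end{proposition}
\begin{proof}
Let $G$ be the compact dual of $\T^2_d$, let $\chi_p$ be the character of $G$ corresponding to $p\in\T^2$, and let $\mu$ be the measure on $G$ with $f(p)=\int{\chi_p\dd\mu}$. For $s\in L_2(|\mu|)$ put
\begin{equation*}
f_s(p):=\int{\chi_ps\dd\mu}\quad\text{and}\quad\Sigma_s:=\{p\in\T^2:f_s(p)\neq0\}.
\end{equation*}
Let $S$ be the intersection, over all finite $E\subset\T^2$, of the weak closures of $\{\chi_p:p\notin E\}$ in $L_2(|\mu|)$. This is weakly compact and invariant under multiplication by each $\chi_p$. Every $s\in S$ has the following three properties.
\begin{enumerate}[label=(\roman*)]
\item\label{pt.gap} \emph{$|f_s|\geq c$ on $\Sigma_s$.} Indeed there is a net $(p_\alpha)$ with $\chi_{p_\alpha}\rightarrow s$ weakly, and then $f_s(p)=\lim_\alpha f(p+p_\alpha)$ for every $p$.
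\item\label{pt.translate} \emph{A translate of $\Sigma_s$ lies in $\Sigma$.} Passing to a subnet we may suppose that $p_\alpha\rightarrow q$ in the usual topology of $\T^2$. If $p\in\Sigma_s$ then eventually $p+p_\alpha\in\Sigma$, and so $p+q\in\Sigma$ since $\Sigma$ is closed.
\item\label{pt.infinite} \emph{$\Sigma_s$ is empty or infinite.} This is Helson's translation lemma \cite[\S3.5]{Rud}. Let $\mu_a$ be the absolutely continuous part of $\mu$ with respect to Haar measure. By the Riemann-Lebesgue lemma and the definition of $S$ we have $\int{\chi_ps\dd\mu_a}=0$ for all $p$. Hence $s\mu_a=0$ and $s\mu$ is singular. If $\Sigma_s$ is finite then $s\mu$ is also absolutely continuous, and so is zero.
\end{enumerate}

The set $T:=\{s\in S:|f_s(0)|\geq c\}$ is weakly compact. It is non-empty because $\Sigma$ is infinite, so that the weak closures of the sets $\{\chi_p:p\in\Sigma\setminus E\}$ have the finite intersection property. The norm of $L_2(|\mu|)$ is weakly lower semicontinuous, so the set $T_0$ of elements of $T$ of least norm is non-empty and weakly compact. On a sphere in a Hilbert space the weak and norm topologies agree, so $T_0$ is compact in norm.

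Fix $s\in T_0$. Then $0\in\Sigma_s$, so $\Sigma_s$ is infinite by \ref{pt.infinite}. By \ref{pt.gap} we have $\chi_ps\in T$ for all $p\in\Sigma_s$, and since $\chi_ps$ has the same norm as $s$ it lies in $T_0$. By compactness there is an infinite $P\subset\Sigma_s$ such that
\begin{equation*}
\sup_{q\in\T^2}{|f_s(q+p)-f_s(q+p')|}\leq\|\mu\|^{1/2}\|\chi_ps-\chi_{p'}s\|_{L_2(|\mu|)}<c\text{ for all }p,p'\in P.
\end{equation*}
By \ref{pt.gap} again, $q+p\in\Sigma_s$ if and only if $q+p'\in\Sigma_s$. The group $V:=\{v:v+\Sigma_s=\Sigma_s\}$ therefore contains $P-P$, and is infinite. Since $0\in\Sigma_s$ we have $V\subset\Sigma_s$, and the result follows from \ref{pt.translate}.
\end{proof}

\section{The limiting argument}\label{sec.limit}

The local norm $\|\Delta_{p,\delta}g\|_{A(\T^2)}$, as a function of $p$, is a sum of absolute values, and it is not clear that it has small algebra norm. We replace it by a weighted sum of squares, which does.
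\begin{lemma}\label{lem.limit}
Suppose that $\Sigma\subset\T^2$, $c,L>0$, and $g_1,g_2,\dots$ have norm at most $L$ in $A(\T^2)$. Suppose also that
\begin{enumerate}[label=(\roman*)]
\item if $p\in\Sigma$ then $\liminf_n\|\Delta_{p,\delta}g_n\|_{A(\T^2)}\geq c$ for all $\delta\in(0,1/4]$;
\item if $p\notin\Sigma$ then $\lim_n\|\Delta_{p,\delta}g_n\|_{A(\T^2)}=0$ for all sufficiently small $\delta$.
\end{enumerate}
Then there is $f\in B(\T^2_d)$ with $f=0$ off $\Sigma$ and $f\geq c^2/L$ on $\Sigma$.
\end{lemma}
\begin{proof}
Fix $n$ and $\delta$. For $k\in\Z^2$ let $b_k(p)$ be the $k$th Fourier coefficient of $\Delta_{p,\delta}g_n$, so that
\begin{equation*}
b_k(p)=\sum_{l\in\Z^2}{\wh{\Delta_{0,\delta}}(l)\wh{g_n}(k-l)e(-l\cdot p)}.
\end{equation*}
As a function of $p$ this is in $A(\T^2)$, with norm $m_k:=\sum_l{\wh{\Delta_{0,\delta}}(l)|\wh{g_n}(k-l)|}$. Moreover $\sum_km_k=\|g_n\|_{A(\T^2)}\leq L$. Define
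\begin{equation*}
f_{n,\delta}:=\sum_{k:m_k\neq0}{\frac{b_k\overline{b_k}}{m_k}}.
\end{equation*}
Since $A(\T^2)$ is a Banach algebra, $\|f_{n,\delta}\|_{A(\T^2)}\leq\sum_km_k\leq L$. The Cauchy-Schwarz inequality and the bound $|b_k(p)|\leq m_k$ give, respectively, the two inequalities in
\begin{equation*}
L^{-1}\|\Delta_{p,\delta}g_n\|_{A(\T^2)}^2\leq f_{n,\delta}(p)\leq\|\Delta_{p,\delta}g_n\|_{A(\T^2)}.
\end{equation*}
All the $f_{n,\delta}$ lie in the ball of radius $L$ in $B(\T^2_d)$, which is compact under pointwise convergence. Let $f_\delta$ be a cluster point of $f_{n,\delta}$ as $n\rightarrow\infty$, and let $f$ be a cluster point of $f_{1/j}$ as $j\rightarrow\infty$. If $p\in\Sigma$ then $f_\delta(p)\geq c^2/L$ for all $\delta$, and if $p\notin\Sigma$ then $f_\delta(p)=0$ for all sufficiently small $\delta$. So $f$ is as required.
\end{proof}

\section{Kahane's calculation}\label{sec.pl}

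Here we follow the computation in \cite[Ch.\ VI, \S2]{Kah70}, keeping track of the leading constant.
\begin{proposition}\label{prop.pl}
Suppose that $\phi$ is piecewise linear with exactly $n\geq2$ distinct slopes. Then there is a bounded function $\kappa:\Z\rightarrow[n/\pi,\infty)$ such that
\begin{equation*}
\|e(z\phi)\|_{A(\T)}=(\kappa(z)+o_{|z|\rightarrow\infty}(1))\log|z|.
\end{equation*}
Moreover $\limsup_{|z|\rightarrow\infty}\kappa(z)=2/\pi$ if and only if $\phi$ has the form (\ref{eqn.extremal}).
\end{proposition}
\begin{proof}
Implied constants may depend on $\phi$. Let $x_0<\dots<x_m=x_0+1$ list the singular points over a period, and let $a_j$ be the slope on $[x_j,x_{j+1}]$. For $z,k\in\Z$ and each slope $a$ put
\begin{equation*}
E_j(z,k):=e(z\phi(x_j)-kx_j)\quad\text{and}\quad S_a(z,k):=\sum_{0\leq j<m:\,a_j=a}{(E_{j+1}(z,k)-E_j(z,k))}.
\end{equation*}
Then $E_m=E_0$ and $\sum_aS_a=0$. Unless $k=za$ for some $a$, integration gives
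\begin{equation*}
\wh{e(z\phi)}(k)=\sum_a{\frac{S_a(z,k)}{2\pi i(za-k)}}.
\end{equation*}
Let $\eta$ be a third of the least distance between distinct slopes. The $k$ within distance $1$ of some $za$ contribute $O(1)$ to the norm. If $1\leq|k-za|\leq\eta|z|$ then the terms belonging to the other slopes are $O(1/|z|)$. If $|k-za|>\eta|z|$ for every $a$, then since $\sum_aS_a=0$ the whole sum is $O(|z|\sum_a|k-za|^{-2})$. Altogether
\begin{equation}\label{eqn.window}
\|e(z\phi)\|_{A(\T)}=\frac{1}{2\pi}\sum_a{\sum_{1\leq|k-za|\leq\eta|z|}{\frac{|S_a(z,k)|}{|k-za|}}}+O(1).
\end{equation}

We can write $|S_a(z,k)|=\Psi_a(z\mathbf{y}-k\mathbf{x})$, where $\Psi_a$ is continuous on $\T^m$, $\mathbf{x}:=(x_j)_{j<m}$ and $\mathbf{y}:=(\phi(x_j))_{j<m}$. The averages $\frac{1}{K}\sum_{k=1}^K\Psi_a(\zeta-k\mathbf{x})$ converge uniformly in $\zeta\in\T^m$, since this is true for characters and hence for all continuous functions. The limit $\Psi_a^*$ is continuous and invariant under translation by $\mathbf{x}$. So the average of $|S_a(z,\cdot)|$ over $K$ consecutive integers tends to $\Psi_a^*(z\mathbf{y})$, uniformly in $z$ and in the position of the block. Partial summation in (\ref{eqn.window}) now gives the asymptotic with
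\begin{equation*}
\kappa(z):=\frac{1}{\pi}\sum_a{\Psi_a^*(z\mathbf{y})}.
\end{equation*}
Adjacent intervals have different slopes, so $S_a$ is a non-empty sum of terms $\pm E_j$ with the $x_j$ distinct in $\T$. For any one of these terms the mean of $S_a\overline{E_j}$ over $k$ is $\pm1$. Hence $\Psi_a^*(z\mathbf{y})\geq1$ and $\kappa(z)\geq n/\pi$.

Suppose that $\limsup\kappa(z)=2/\pi$. There are arbitrarily large $z$ with $z\mathbf{y}$ arbitrarily close to $\mathbf{y}$, so $\kappa(1)=2/\pi$. Thus there are two slopes, which alternate, $m$ is even, and
\begin{equation*}
S(k):=\sum_{j=0}^{m-1}{(-1)^jE_j(1,k)}
\end{equation*}
is such that $|S|$ has mean $1$. For each $j$ the function $|S|-\Re((-1)^j\overline{E_j(1,\cdot)}S)$ is non-negative and almost periodic with mean $0$, so it is identically $0$. It follows that for $k$ in $Z:=\{k:S(k)\neq0\}$ the numbers $(-1)^jE_j(1,k)$ are all equal, and $|S(k)|=m$. In particular $Z$ has density $1/m$.

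If $k,k'\in Z$ then $k-k'$ annihilates the subgroup of $\T$ generated by the $x_j-x_0$. This subgroup therefore has finite order $d\geq m$, and $Z$ lies in one residue class modulo $d$. Hence $d=m$ and $x_j=x_0+j/m$. For $k\in Z$ we get
\begin{equation*}
-1=E_{j+1}(1,k)/E_j(1,k)=e((a_j-k)/m),
\end{equation*}
so $a_0$ and $a_1$ are integers which are congruent modulo $m$. Taking $q:=m/2$, $r:=(a_0-a_1)/m$, $w:=a_0-rq$ and $y:=-qx_0$, we obtain (\ref{eqn.extremal}).

Conversely, a map of the form (\ref{eqn.extremal}) has $m=2|q|$ equally spaced singular points, and two integer slopes which are congruent modulo $m$. Then $E_j=E_0e(j(za_0-k)/m)$. For both slopes $|S_a(z,k)|$ is therefore $m$ when $za_0-k\equiv m/2\pmod m$, and $0$ otherwise. Hence $\kappa(z)=2/\pi$ for all $z$.
\end{proof}

\section{Taylor's factorisation theorem}\label{sec.taylor}

In this section we prove Theorem \ref{thm.single}; nothing here is needed for the other results. A continuous $f:\T\rightarrow\C\setminus\{0\}$ can be written as
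\begin{equation}\label{eqn.polar}
f(x)=|f(x)|e(wx+u(x))\text{ with }w\in\Z\text{ and }u:\T\rightarrow\R\text{ continuous}.
\end{equation}
Here $u$ is unique up to adding an integer, and we put $\Omega(f):=\max u-\min u$. We have $\Omega(f_1f_2)\leq\Omega(f_1)+\Omega(f_2)$ and $\Omega(\exp h)\leq\|h\|_\infty$, and $\Omega(f)\leq1$ if $\|f-1\|_\infty<1$.

We shall pass to an ultraproduct and then use Taylor's description of invertible measures, which is the analogue of Cohen's theorem for the first cohomology group.
\begin{theorem}[Taylor {\cite{Tay71,Tay73}}]\label{thm.taylor}
Suppose that $\Lambda$ is a discrete Abelian group, and $\mathcal{B}$ is a closed translation-invariant subalgebra of $B(\Lambda)$ containing the constants. Then every invertible $F\in\mathcal{B}$ factorises as $F=f_1\cdots f_m\exp h$, where $h\in\mathcal{B}$ and each $f_i$ is an invertible element of $\mathcal{B}$ of the form
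\begin{equation*}
f_i=\lambda_i+a_i\circ\pi_i.
\end{equation*}
Here $\lambda_i\in\C$, $\pi_i$ is a homomorphism from $\Lambda$ to a locally compact Abelian group $\Lambda_i$, and $a_i\in C_0(\Lambda_i)$.
\end{theorem}
Taylor works with semisimple commutative convolution measure algebras having an identity of norm $1$. In that language, every invertible element is an exponential times finitely many invertible elements, each of which lies in the span of the identity and a group algebra. A group algebra is an $L$-subalgebra isomorphic, as an ordered Banach algebra, to $L_1(H)$ for a locally compact Abelian group $H$.

To reach the form above, consider the measures whose transforms lie in $\mathcal{B}$. They form a closed algebra which is invariant under multiplication by characters, and hence, by density of trigonometric polynomials, closed under absolute continuity. It is therefore an $L$-subalgebra of a measure algebra, and Taylor's theorem applies. On a copy of $L_1(H)$ inside it, multiplication by $\gamma\in\Lambda$ is an automorphism preserving moduli, so it is multiplication by a character $\pi(\gamma)$ of $H$. The transforms of these measures thus have the form $a\circ\pi$ with $a\in C_0(\wh{H})$.

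The next lemma will bound the contribution of each $f_i$.
\begin{lemma}\label{lem.wind}
Suppose that $f:\T\rightarrow\C$ is continuous with $|f|\geq1$, $\lambda\in\C$, and $y_1,\dots,y_K\in\T$. Suppose that every $x\in\T$ satisfies at least one of
\begin{enumerate}[label=(\roman*)]
\item\label{pt.const} $|f(x)-\lambda|\leq1/2$;
\item\label{pt.period} $\|f(\cdot+x-y_k)-f\|_\infty\leq1/2$ for some $k$.
\end{enumerate}
Then $\Omega(f)\leq K+1$.
\end{lemma}
\begin{proof}
Write $f$ as in (\ref{eqn.polar}); conjugating $f$ and $\lambda$ if necessary, we may assume $w\geq0$. We use the fact that if $|\zeta|\geq1$ and $|\zeta'-\zeta|\leq1/2$, then the arguments of $\zeta$ and $\zeta'$ differ by at most $1/12$ of a full turn.

Suppose that $x$ satisfies \ref{pt.period}. The continuous function $u(\cdot+x-y_k)-u$ stays within $1/12$ of a fixed coset of $\Z$, so its values lie in an interval of length $1/6$. It has mean $0$, so it is at most $1/6$ in modulus. Evaluating at $y_k$ gives $|u(x)-u(y_k)|\leq1/6$.

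Suppose that every point of an interval $[x,x']\subset\R$ satisfies \ref{pt.const}. Then $t\mapsto wt+u(t)$ stays within $1/12$ of a fixed coset of $\Z$ on this interval. Since $w\geq0$ it follows that $u(x')-u(x)\leq1/6$.

Now let $b\in[\min u,\max u-1/2]$. As $u$ is periodic, there is an interval $[x,x']$ with $u(x)=b$ and $u(x')=b+1/2$, on which $u$ takes values in $[b,b+1/2]$. By the previous paragraph it contains a point satisfying \ref{pt.period}, and so $b\in[u(y_k)-2/3,u(y_k)+1/6]$ for some $k$. Hence $\Omega(f)-1/2\leq5K/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.single}]
We have $\Omega(e(z\phi))=|z|\Omega(e(\phi))$, and $\Omega(e(\phi))=0$ only if $\phi$ is linear. Both assertions therefore follow once we show that $\Omega$ is bounded on the unimodular functions of norm at most $M$ in $A(\T)$. Suppose instead that $F_n$ is a sequence of such functions with $\Omega(F_n)\rightarrow\infty$.

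Let $\mathcal{U}$ be a non-principal ultrafilter on $\N$, and say a property holds for \emph{most} $n$ if it holds on a set in $\mathcal{U}$. Let $\Lambda:=\T^{\N}$ with the discrete topology. A bounded sequence $(v_n)$ in $A(\T)$ defines a function
\begin{equation*}
v(x):=\lim_{n\rightarrow\mathcal{U}}{v_n(x_n)}\text{ for }x\in\Lambda,
\end{equation*}
and we call such functions \emph{internal}. They belong to $B(\Lambda)$ because balls there are closed under pointwise limits. By choosing each $x_n$ to be an extremal point we see that
\begin{equation}\label{eqn.los}
\sup|v|=\lim_{n\rightarrow\mathcal{U}}{\max|v_n|}\quad\text{and}\quad\inf|v|=\lim_{n\rightarrow\mathcal{U}}{\min|v_n|},
\end{equation}
and the same holds for any uniformly bounded sequence of continuous functions.

The internal functions form a translation-invariant algebra containing the constants; let $\mathcal{B}$ be its closure in $B(\Lambda)$. The function $F$ defined by $(F_n)$ is invertible in $\mathcal{B}$, with inverse $\overline{F}$. Let $F=f_1\cdots f_m\exp h$ be the factorisation from Theorem \ref{thm.taylor}. Each $f_i$ is bounded away from zero, and by absorbing constants into $h$ we may assume that $|f_i|\geq2$. Choose internal functions $f_i'$ and $h'$, defined by sequences $(f'_{i,n})$ and $(h'_n)$, approximating $f_i$ and $h$ so well that
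\begin{equation*}
\|f_i'-f_i\|_\infty\leq\frac{1}{10}\text{ for all }i\quad\text{and}\quad\left\|\frac{F}{f_1'\cdots f_m'\exp h'}-1\right\|_\infty\leq\frac12.
\end{equation*}
By (\ref{eqn.los}), for most $n$ we have $|f'_{i,n}|\geq1$ for all $i$, and
\begin{equation}\label{eqn.omega}
\Omega(F_n)\leq\sum_{i=1}^m{\Omega(f'_{i,n})}+\|h_n'\|_\infty+1.
\end{equation}

Fix $i$. The function $a_i$ is uniformly continuous and $\{|a_i|\geq1/4\}$ is compact. So there are $y^1,\dots,y^K\in\Lambda$ such that every $x\in\Lambda$ has
\begin{equation*}
|f_i(x)-\lambda_i|<\tfrac14\quad\text{or}\quad\|f_i(\cdot+x-y^k)-f_i\|_\infty\leq\tfrac14\text{ for some }k.
\end{equation*}
It follows that every $x\in\Lambda$ has
\begin{equation}\label{eqn.dichotomy}
|f_i'(x)-\lambda_i|<\tfrac12\quad\text{or}\quad\|f_i'(\cdot+x-y^k)-f_i'\|_\infty<\tfrac12\text{ for some }k.
\end{equation}
We claim that for most $n$ the function $f'_{i,n}$ satisfies the hypotheses of Lemma \ref{lem.wind} with $\lambda_i$ and $y^1_n,\dots,y^K_n$. If not, then for most $n$ there is $x_n\in\T$ at which both \ref{pt.const} and \ref{pt.period} fail. By (\ref{eqn.los}) the resulting point $x\in\Lambda$ contradicts (\ref{eqn.dichotomy}).

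Hence $\Omega(f'_{i,n})\leq K+1$ for most $n$, where $K$ does not depend on $n$. The sequence $(h_n')$ is bounded, so (\ref{eqn.omega}) shows that $\Omega(F_n)$ is bounded on a set in $\mathcal{U}$. This contradicts $\Omega(F_n)\rightarrow\infty$.
\end{proof}

\end{document}
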